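\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\N{\mathbb N}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\T{\mathbb T}
\def\Q{\mathbb Q}\def\E{\mathbb E}
\newcommand{\Act}{\operatorname{Act}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\err}{\operatorname{err}}

\begin{document}
\title{Anti-classification results for actions of locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that isomorphism of ergodic probability-preserving actions of a locally compact second countable group $G$ is a Borel relation if and only if $G$ is compact. For every non-compact $G$ the relation is complete analytic, already on free weakly mixing actions. This settles the amenable and the non-unimodular cases, which remained after the work of Foreman--Rudolph--Weiss, Gardella--Lupini, and Foreman--Weiss. We also show that the isomorphism problem of any amenable group reduces continuously to that of any group without property~(T). In particular, all non-compact amenable groups, such as $\Z$, $\R$, $\Q_p$, and the affine group of the line, have isomorphism problems of exactly the same complexity.
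\end{abstract}
\maketitle

\section{Introduction}

In 1932 J.~von Neumann \cite{Ne} proposed to classify ergodic systems up to isomorphism. His systems were mostly flows, and the problem makes sense for the actions of any locally compact second countable (lcsc) group $G$. Throughout, an \emph{action} preserves a probability measure on a standard Borel space. If $G$ is compact, the problem has a simple answer: every ergodic action is a homogeneous space $G/L$, and the conjugacy class of $L$ is a complete invariant.

For $G=\Z$ and $G=\R$ there is no such answer. M.~Foreman, D.~Rudolph, and B.~Weiss \cite{FRW} proved that the isomorphic pairs of ergodic actions form a complete analytic set, and hence not a Borel set. For $G=\Z$ it was known earlier that countable structures cannot serve as complete invariants \cite{Hj,FW04}. A.~Kechris \cite[18.(IVb)]{Ke10} asked whether isomorphism is Borel for other countable groups. After results of A.~T\"ornquist \cite{To} and of I.~Epstein and T\"ornquist \cite{ET}, a negative answer for all non-amenable unimodular lcsc groups was given by E.~Gardella and M.~Lupini \cite{GL}. These proofs rest on rigidity phenomena which amenable groups do not have.

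Foreman and Weiss \cite{FW25} recently took up the problem for lcsc groups and pointed out that the amenable case was open. They solved it for countable groups that map onto $\Z$ and for lcsc groups that map onto $\R$, by pulling actions back along the homomorphism. This does not reach the isometry group of $\R^d$. Nor does it reach $\Q_p$, which has no non-trivial discrete subgroup, or $\Z_p^\times\ltimes\Q_p$, which has only countably many irreducible representations.

In this paper we treat all lcsc groups. Let $\Act(G)$ be the Polish space of actions of $G$ on the unit interval (see Section~\ref{subsec:space}).

\begin{maintheorem}\label{thm:A}
Let $G$ be an lcsc group. Isomorphism of ergodic $G$-actions is a Borel relation if and only if $G$ is compact. If $G$ is not compact, then
\[
\{(\alpha,\beta):\alpha\text{ and }\beta\text{ are free, weakly mixing, and isomorphic}\}\subset\Act(G)\times\Act(G)
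\]
is a complete analytic set.
\end{maintheorem}

If $G$ has property (T) or the Haagerup property, then ``weakly mixing'' can be replaced by ``mixing''. Non-compact groups with property (T) are unimodular and non-amenable, so the new cases of non-Borelness all concern groups without property~(T). For these we prove a comparison theorem.

\begin{maintheorem}\label{thm:B}
Let $H$ be an amenable lcsc group and $G$ an lcsc group without property~(T). Then isomorphism of ergodic $H$-actions is continuously reducible to isomorphism of free weakly mixing $G$-actions. In particular, the latter is not classifiable by countable structures.
\end{maintheorem}

No relation between $G$ and $H$ is assumed. For amenable groups the theorem applies in both directions, and it identifies the isomorphism problem with the classical one.

\begin{maintheorem}\label{thm:C}
Let $G$ be a non-compact amenable lcsc group. Each of the following relations is continuously reducible to the other two: isomorphism of ergodic $G$-actions, isomorphism of free mixing $G$-actions, and isomorphism of ergodic transformations.
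\end{maintheorem}

We do not know whether Theorem~\ref{thm:B} holds for all non-compact $G$ with property~(T).

\subsection{Strategy of proof}
We use the following notions from descriptive set theory \cite{Ke95}.

\begin{defn}
A map $f$ \emph{reduces} a set $A$ to a set $B$ if $A=f^{-1}(B)$. It \emph{reduces} an equivalence relation $E$ to an equivalence relation $E'$ if $f\times f$ reduces $E$ to $E'$ as sets. An analytic set is \emph{complete analytic} if every analytic set is reduced to it by a Borel map. An equivalence relation is \emph{classifiable by countable structures} if a Borel map reduces it to isomorphism of countable graphs.
\end{defn}

Most of the paper is devoted to the next theorem.

\begin{thm}\label{thm:functor}
Let $H$ be an amenable lcsc group and $G$ an lcsc group without property~(T). One can assign to every ergodic $H$-action $Y$ a free weakly mixing $G$-action $X_Y$, continuously in $Y\in\Act(H)$, in such a way that:
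\begin{enumerate}
\item $X_{Y'}$ is a factor of $X_Y$ if and only if $Y'$ is a factor of $Y$.
\item $X_{Y'}$ is isomorphic to $X_Y$ if and only if $Y'$ is isomorphic to $Y$.
\end{enumerate}
If $G$ has the Haagerup property, then all $X_Y$ can be taken to be mixing.
\end{thm}

For the remaining groups we use S.~Popa's cohomological method \cite{Po06,Po07}, as was done in \cite{To,GL}. We include the short argument because it gives mixing actions.

\begin{prop}\label{prop:T}
If $G$ is non-compact and has property~(T), then isomorphism of countable abelian groups is Borel reducible to isomorphism of free mixing $G$-actions.
\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:A}, \ref{thm:B}, and \ref{thm:C}]
Theorem~\ref{thm:B} follows from Theorem~\ref{thm:functor}; for its last sentence take $H=\Z$ and apply \cite{Hj,FW04}. A non-compact amenable group has the Haagerup property and fails property~(T), so Theorem~\ref{thm:C} follows as well.

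Lemma~\ref{lem:borel} below covers compact groups and shows that the set in Theorem~\ref{thm:A} is analytic. Isomorphism is complete analytic both for ergodic transformations \cite{FRW} and for countable abelian groups \cite{FS}. If $G$ is not compact, one of these two relations reduces to our set, by Theorem~\ref{thm:B} or by Proposition~\ref{prop:T}. The same reduction shows that isomorphism of ergodic $G$-actions is not Borel.
\end{proof}

\subsection{Outline of the paper}
A group without property (T) has a weakly mixing action $Z$ with independent finite-valued random variables $u_1,u_2,\dots$ that are closer and closer to being invariant. Such a sequence defines a cocycle $c$ with values in $H$. These ideas go back to Connes--Weiss \cite{CW} and Jones--Schmidt \cite{JS}. For a suitable $c$, one can recover $Y$ from the skew product $Z\times_cY$ \emph{together with} $c$, as its Mackey range. The difficulty is that an isomorphism of skew products has no reason to respect $Z$ or $c$.

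We force it to respect the cohomology class of $c$ by adding a chain of codewords $\xi_0,\xi_1,\dots$, in which $\xi_{n-1}$ is the letter of $\xi_n$ at position $u_n$. Chains of this kind come from A.~Vershik's theory of filtrations \cite{Ve}; see \cite{CL} for the split-word processes and for an example of B.~Tsirelson. In Section~\ref{sec:codes} we choose the codes at random, so that they have no approximate symmetries.

In Section~\ref{sec:build} we build $X_Y$, along with probability measures $\nu_n$ on $G$. A step of law $\nu_n$ almost surely keeps $\xi_n$, up to a small error, and resamples $u_n$. It also erases a prescribed finite amount of information about $Z$, much as in Vershik's lacunary isomorphism theorem. Every factor map $X_Y\to X_{Y'}$ commutes with these steps. In Section~\ref{sec:proof} we use this to decode the codewords of $X_{Y'}$ from those of $X_Y$, level by level and with summable loss. The absence of symmetries then shows that the two chains eventually coincide, and Theorem~\ref{thm:functor} follows. Section~\ref{sec:T} proves Proposition~\ref{prop:T}.

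\section{Preliminaries}

\subsection{Some basics on group actions}
We write $[r]=\{1,\dots,r\}$ and denote the identity of a group by $1$. For probability vectors on a finite set,
\[
d(p,p')=\tfrac12\sum_b|p(b)-p'(b)|=1-\sum_b\min(p(b),p'(b))
\]
is the total variation distance. For a finite-valued random variable $\zeta$ and a $\sigma$-algebra $\mathcal A$ we put
\[
\err(\zeta\mid\mathcal A)=\min\{\mathbb P(\zeta\neq\hat\zeta):\hat\zeta\text{ is $\mathcal A$-measurable}\}
=1-\E\max_b\mathbb P(\zeta=b\mid\mathcal A).
\]
We identify a finite partition $\mathcal Q$ with the algebra it generates, and $\mathcal Q(z)$ is the atom containing $z$.

An action of $G$ on $(X,\mu)$ is a continuous homomorphism into $\Aut(X,\mu)$ with the weak topology. A \emph{factor map} is a measure-preserving map $\Phi$ such that, for each $g$, $\Phi(gx)=g\Phi(x)$ almost everywhere. Every action can be realized by a continuous action on a compact metric space, and factor maps between realizations can be made equivariant everywhere on an invariant conull set \cite[Theorem 2.1.19 and Appendix B]{Zi}. An action is \emph{free} if almost all stabilizers are trivial. Extensions of free actions are free.

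A unitary representation is \emph{weakly mixing} if it has no non-zero finite-dimensional subrepresentation, and \emph{mixing} if its coefficients vanish at infinity. Both properties pass to direct sums and to tensor products with arbitrary representations. An action is (weakly) mixing if its representation on $L^2_0(X)=L^2(X)\ominus\mathbb C$ is.

\begin{lem}\label{lem:mean}
Let $Z$ be an ergodic $G$-action, $\mathcal R$ a finite partition of $Z$, and $\delta>0$. There is a finitely supported symmetric probability measure $\nu$ on $G$ such that the law of $\mathcal R(gz)$ for $g\sim\nu$ is, on average over $z$, within distance $\delta$ of the law of $\mathcal R$.
\end{lem}

\begin{proof}
Consider the vector $(1_R-\mu(R))_{R\in\mathcal R}$ in $L^2_0(Z)^{\mathcal R}$. The element of least norm in the closed convex hull of its orbit is invariant, hence zero. So some finitely supported $\nu_0$ averages it to a vector of arbitrarily small norm. Let $\nu$ be the law of $g_1g_2^{-1}$ for independent $g_1,g_2\sim\nu_0$. It is symmetric, and the additional averaging does not increase the norm.
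\end{proof}

\subsection{The space of actions}\label{subsec:space}
Let $\Act(G)$ be the set of actions on $[0,1]$ with Lebesgue measure. It is Polish for the topology of uniform convergence on compact subsets of $G$. Isomorphism is the orbit relation of conjugation by $\Aut([0,1])$, so it is analytic.

\begin{lem}\label{lem:borel}
The ergodic, the weakly mixing, and the free actions form Borel subsets of $\Act(G)$. If $G$ is compact, isomorphism of ergodic actions is Borel.
\end{lem}

\begin{proof}
An action $\alpha$ is ergodic if and only if $0$ lies in the closed convex hull of the orbit of each $f\in L^2_0$. This can be tested on countable dense sets of functions and group elements. Weak mixing is ergodicity of $\alpha\times\alpha$.

Let $G$ act by right translation on the weak$^*$ compact unit ball of $L^\infty(G)$. The map $x\mapsto(g\mapsto\alpha_gx)$ identifies $\alpha$ with an invariant measure on this ball, whose moments depend continuously on $\alpha$. The map from points to their stabilizers is Borel. Hence the law of the stabilizer is a Borel function of $\alpha$. This law detects freeness. For compact $G$ it is a complete invariant of ergodic actions, since these are transitive.
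\end{proof}

\subsection{Poisson and Gaussian actions}\label{subsec:poisson}
Let $G$ be non-compact and let $M$ be an atomless standard probability space. We denote by $\Pi(M)$ the Poisson point process on $G\times M$ whose intensity is the product of left Haar measure with the measure of $M$. The group acts by left translation. The action is mixing because disjoint regions are independent. It is free because the $M$-coordinates, called \emph{marks}, are almost surely distinct, so that an element fixing a configuration fixes each of its points.

\begin{fact}[\cite{BV}; see {\cite[Sections 2.12, 6.3, and A.7]{BHV}}]\label{fact:BV}
An lcsc group without property (T) has a weakly mixing unitary representation with almost invariant vectors. The Gaussian action of a (weakly) mixing representation, regarded as an orthogonal one, is (weakly) mixing.
\end{fact}

By definition, $G$ has the \emph{Haagerup property} if it has a mixing representation with almost invariant vectors.

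\begin{lem}\label{lem:gauss}
If $G$ does not have property (T), it has a weakly mixing action $Z_*$ with the following property. For all $r\in\N$, compact $C\subset G$, and $\delta>0$ there is a uniformly distributed $u:Z_*\to[r]$ with $\mathbb P(u\circ g\neq u)\le\delta$ for all $g\in C$. If $G$ also has the Haagerup property, $Z_*$ can be taken to be mixing.
\end{lem}

\begin{proof}
Take the Gaussian action from Fact~\ref{fact:BV}. An almost invariant unit vector gives a standard Gaussian variable $\gamma$ with $\sup_{g\in C}\|\gamma\circ g-\gamma\|_2$ as small as we wish. Divide $\R$ into $r$ intervals of equal Gaussian measure and let $u$ be the index of the interval containing $\gamma$.
\end{proof}

\subsection{F\o lner couplings}
Amenability of $H$ is used only in the next lemma.

\begin{lem}\label{lem:folner}
Let $O_1,\dots,O_k\subset H$ be non-empty open sets and $\varepsilon>0$. There is a finite set $\Lambda\subset H$ such that for every sufficiently large $r$ there are a map $a:[r]\to\Lambda$ and probability measures $\pi_1,\dots,\pi_k$ on $[r]^2$ with uniform marginals and
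\[
\pi_j\{(u,\tilde u):a(\tilde u)a(u)^{-1}\in O_j\}\ge1-\varepsilon\qquad(1\le j\le k).
\]
\end{lem}

\begin{proof}
Choose $h_j\in O_j$ and a symmetric open neighborhood $V$ of $1$ with $Vh_jV\subset O_j$ for all $j$. Reiter's condition gives a compactly supported probability measure $\sigma$ on $H$ within total variation $\varepsilon/3$ of each left translate $h_j\sigma$. Choose a Borel map $\tau$ on its support with finite range $\Lambda$ and $\tau(h)\in Vh$.

For each $j$ we can couple $h,\tilde h\sim\sigma$ so that $\tilde h=h_jh$ with probability at least $1-\varepsilon/3$. On this event $\tau(\tilde h)\tau(h)^{-1}\in O_j$. For large $r$, choose $a$ so that the image of the uniform measure is within $\varepsilon/3$ of $\tau_*\sigma$. Extend the coupling by uniform $u,\tilde u$ such that each of $a(u)=\tau(h)$ and $a(\tilde u)=\tau(\tilde h)$ fails with probability at most $\varepsilon/3$.
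\end{proof}

\section{Rigid codes}\label{sec:codes}

Let $r\ge2^{12}$ be a perfect square, and let $E$ and $E^+$ be sets with $q=r^4$ and $N=r^{16}$ elements. A \emph{code} assigns to each $e\in E^+$ a word $(e(u))_{u\in[r]}$ over the alphabet $E$. We let $D(e)=\{e(u):u\in[r]\}$ be its set of letters and $\mathsf m_e$ the law of $e(u)$ for uniform $u$.

\subsection{Existence}
The essential property below is \ref{C4}. It says that no substitution of letters, even one depending on the position, makes many words resemble many other words.

\begin{lem}\label{lem:code}
There is a code with the following properties.
\begin{enumerate}[label={\rm(C\arabic*)}]
\item\label{C1} For every $u$, the map $e\mapsto e(u)$ takes each value exactly $N/q$ times.
\item\label{C2} For $u\ne v$, the map $e\mapsto(e(u),e(v))$ takes each value in $E^2$ at least $(1-1/r)N/q^2$ times.
\item\label{C3} At most $N/r$ words have a repeated letter.
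\item\label{C4} For every $\kappa:[r]\times E\to E$ there is $B_\kappa\subset E^+$ with $|B_\kappa|\le2r^8$ such that, for all distinct $e,e'\notin B_\kappa$,
\[
\bigl|\{\kappa(u,e(u)):u\in[r]\}\cap D(e')\bigr|<18.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Choose all letters $e(u)$ independently and uniformly. For fixed $u$ the vector of letter counts has at most $(N+1)^q$ possible values, and the constant vector is the most likely one. So \ref{C1} has probability at least
\[
(N+1)^{-qr}\ge\exp(-17r^5\log r).
\]

Each count in \ref{C2} is binomial with mean $r^8$. By Chernoff's bound, \ref{C2} fails with probability at most $r^{10}\exp(-r^6/2)$.

A given word has a repeated letter with probability at most $r^2/q=r^{-2}$. So \ref{C3} fails with probability at most $\binom N{N/r}r^{-2N/r}\le(3/r)^{r^{15}}$.

Fix $\kappa$, and call a pair $(e,e')$ of distinct elements \emph{bad} if it violates the inequality in \ref{C4}. Given the word of $e$, this requires $18$ letters of $e'$ to fall into a set of size at most $r$. The probability of this is at most $r^{18}(r/q)^{18}=r^{-36}$, and the events are independent for disjoint pairs. Put $t=r^8$. The probability that some $\kappa$ has $t$ disjoint bad pairs is at most
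\[
q^{rq}N^{2t}r^{-36t}=r^{4r^5-4r^8}.
\]
Otherwise \ref{C4} holds, with $B_\kappa$ the union of a maximal family of disjoint bad pairs.

Each of the three failure probabilities is less than $\exp(-r^6/4)$. Since $r/4>18\log r$, their sum is less than the probability of \ref{C1}.
\end{proof}

We fix such a code. Let $\Gamma\subset E^+$ consist of the words without repeated letters that lie outside $B_\kappa$ for $\kappa(u,b)=b$. Then
\begin{equation}\label{eq:good}
|E^+\setminus\Gamma|\le\frac{2N}r,\qquad\text{and}\qquad d(\mathsf m_e,\mathsf m_{e'})\ge1-\frac{18}r\ \text{ for distinct }e,e'\in\Gamma.
\end{equation}

\subsection{Averaging and decoding}
Both $E$ and $E^+$ carry the uniform probability measure.

\begin{lem}\label{lem:contract}
If $f:E\to\R$ has mean zero and $f^+(e)=\frac1r\sum_uf(e(u))$, then $\|f^+\|_2^2\le\frac2r\|f\|_2^2$.
\end{lem}

\begin{proof}
For $u\ne v$, properties \ref{C1} and \ref{C2} show that the law of $(e(u),e(v))$ is $1-1/r$ times the uniform measure plus $1/r$ times a probability measure with uniform marginals. Hence the mean of $f(e(u))f(e(v))$ is at most $\|f\|_2^2/r$. The terms with $u=v$ contribute another $\|f\|_2^2/r$.
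\end{proof}

In the next lemma it matters that the coefficient of the first term is exactly $1$, because we will iterate the estimate infinitely often. The proof is a weighted form of the Johnson bound from list decoding.

\begin{lem}\label{lem:decode}
Let $\zeta$ be a uniformly distributed random element of $E^+$, and let $p$ be an $\mathcal A$-measurable random probability vector on $E$. Then
\[
\err(\zeta\mid\mathcal A)\le\E\,d(p,\mathsf m_\zeta)+11r^{-1/2}.
\]
\end{lem}

\begin{proof}
Put $\vartheta=10r^{-1/2}$ and $\bar p=\min(p,1/r)$. For $e\in\Gamma$ we have $1-d(p,\mathsf m_e)=\bar p(D(e))$. Define $w_p(e)=\max(\bar p(D(e))-\vartheta,0)$ for $e\in\Gamma$, and $w_p(e)=0$ otherwise. We claim that $\sum_ew_p(e)\le1$.

Let $L$ be a set of $k\ge1$ elements on which $w_p>0$. Two of the sets $D(e)$, $e\in L$, share fewer than $18$ letters. By inclusion--exclusion,
\[
k\vartheta<\sum_{e\in L}\bar p(D(e))\le1+\frac{9k^2}r.
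\]
This is impossible for $k=\sqrt r$, so the support of $w_p$ has fewer than $\sqrt r$ elements. Taking $L$ to be this support, we have $9k^2/r\le k\vartheta$, and the claim follows.

Since $w_p$ is $\mathcal A$-measurable, we conclude that
\[
1-\err(\zeta\mid\mathcal A)\ge\E\,w_p(\zeta)\ge1-\E\,d(p,\mathsf m_\zeta)-\vartheta-\mathbb P(\zeta\notin\Gamma).
\]
The last probability is at most $2/r\le r^{-1/2}$ by \eqref{eq:good}.
\end{proof}

\section{Building the reduction}\label{sec:build}

In this section and the next, $G$ and $H$ are as in Theorem~\ref{thm:functor}. In particular, $G$ is not compact. None of the choices below depends on $Y$.

\subsection{Parameters}
For $n\ge1$ let
\[
r_1=2^{12},\qquad r_{n+1}=r_n^4,\qquad\delta_n=r_n^{-2}.
\]
Take sets $E_n$, $n\ge0$, with $|E_n|=r_{n+1}^4$. For each $n\ge1$ fix a code from Lemma~\ref{lem:code} with $r=r_n$, $E=E_{n-1}$, and $E^+=E_n$. We write $\Gamma_n$ for its set $\Gamma$.

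Next we choose maps $a_n:[r_n]\to H$. Let $\Lambda_n=a_1([r_1])\cdots a_n([r_n])$. Let $(O_i)_{i\ge1}$ list a countable base of non-empty open subsets of $H$, each infinitely often. We choose levels $1=n_0<n_1<\cdots$ with $n_i\ge n_{i-1}+2$ such that the following hold.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $a_n\equiv1$ unless $n=n_i$ for some $i\ge1$, and $|\Lambda_n|\le n$ for all $n$.
\item\label{A2} If $n=n_i$ with $i\ge1$ and $A,\tilde A\in\Lambda_{n-1}$, there is a probability measure $\pi_{A,\tilde A}$ on $[r_n]^2$ with uniform marginals such that
\[
\pi_{A,\tilde A}\{(u,\tilde u):\tilde Aa_n(\tilde u)a_n(u)^{-1}A^{-1}\in O_i\}\ge1-1/i.
\]
\end{enumerate}
At step $i$, apply Lemma~\ref{lem:folner} to the open sets $\tilde A^{-1}O_iA$ with $A,\tilde A\in\Lambda_{n_{i-1}}$. The resulting set $\Lambda$ does not depend on $r$, so every sufficiently large $n_i$ works.

\subsection{The base action}
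Let $Z_0=\Pi([0,1])$, and let $Z_n$, $n\ge1$, be copies of the action $Z_*$ from Lemma~\ref{lem:gauss}. The diagonal action on $(Z,\mu_Z)=\prod_{n\ge0}Z_n$ is free and weakly mixing, and it is mixing in the Haagerup case. Let $\mathcal Z_n$ be the invariant $\sigma$-algebra generated by $z_0,\dots,z_n$.

We inductively choose variables $u_n$, measures $\nu_n$, compact sets $C_n\subset G$, and finite partitions $\mathcal Q_n\subset\mathcal Z_n$. We use the notation
\[
S_n=\{1\}\cup\operatorname{supp}\nu_n,\qquad
\mathcal Q_m^{(0)}=\mathcal Q_m,\qquad
\mathcal Q_m^{(j)}=\bigvee_{g\in S_1\cdots S_j}g^{-1}\mathcal Q_m.
\]
Start with a compact neighborhood $C_0$ of $1$ and the trivial partition $\mathcal Q_0$. Stage $n\ge1$ has three steps.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} Choose a uniformly distributed $u_n:Z\to[r_n]$, depending only on $z_n$, with $\mu_Z(u_n\circ g\ne u_n)\le\delta_n$ for all $g\in C_{n-1}$.
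\item\label{S2} Put $\mathcal R_n=\mathcal Q_{n-1}^{(n-1)}\vee\sigma(u_n)$, and choose $\nu_n$ by Lemma~\ref{lem:mean} for $\mathcal R_n$ and $\delta_n$.
\item\label{S3} Choose $C_n\supset C_{n-1}\cup S_n$, and choose $\mathcal Q_n\subset\mathcal Z_n$ refining $\mathcal Q_{n-1}\vee\sigma(u_n)$.
\end{enumerate}
In \ref{S3} we also arrange that every compact set lies in some $C_n$ and that the $\mathcal Q_n$ generate the $\sigma$-algebra of $Z$. Note that $\mathcal R_n$ determines $u_1,\dots,u_n$, and hence it determines
\[
A_n(z)\coloneqq a_1(u_1(z))\cdots a_n(u_n(z))\in\Lambda_n.
\]

By \ref{S1}, for each $g$ and almost every $z$ we have $u_n(gz)=u_n(z)$ for all large $n$. So the sequence in
\[
c(g,z)\coloneqq\lim_{n\to\infty}A_n(gz)A_n(z)^{-1}
\]
is eventually constant. This defines a cocycle with values in a countable subgroup of $H$.

\subsection{The actions $X_Y$}
Let
\[
W=\Bigl\{(z,\xi)\in Z\times\prod_{n\ge0}E_n:\ \xi_{n-1}=\xi_n(u_n(z))\text{ for all }n\ge1\Bigr\}.
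\]
By \ref{C1} and Kolmogorov's theorem, the fiber over $z$ carries a unique probability measure for which every $\xi_n$ is uniform. Integrating over $\mu_Z$ gives a measure $\mu_W$.

Fix $g$. For almost every $z$ and every $\xi$ over $z$, there is a unique $\tilde\xi$ over $gz$ with $\tilde\xi_n=\xi_n$ for all large $n$. We put $g(z,\xi)=(gz,\tilde\xi)$. These maps preserve the fiber measures and satisfy the group law almost everywhere.

For an ergodic $H$-action $(Y,\mu_Y)$ we define
\[
(X_Y,\mu)=(W\times Y,\mu_W\times\mu_Y),\qquad g(z,\xi,y)=(gz,\tilde\xi,c(g,z)y).
\]
We write points as $x=(w,y)=(z,\xi,y)$ and put
\[
y_n(x)=A_n(z)^{-1}y,\qquad\text{so that}\qquad y_0=y,\quad y_{n-1}=a_n(u_n)y_n.
\]
Given $z$, the variables $\xi_n$ and $y_n$ are independent, with the uniform law and the law $\mu_Y$. In particular, $(\xi_n,y_n)$ is independent of $z$.

Since $\sum_{j>n}\delta_j\le\delta_n$, condition \ref{S1} has the following consequence. For $n\ge1$ and $g\in C_n$, outside a set of measure $\delta_n$ we have $u_j(gz)=u_j(z)$ for all $j>n$, and therefore
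\begin{equation}\label{eq:inv}
\xi_n(gx)=\xi_n(x),\qquad y_n(gx)=y_n(x),\qquad c(g,z)=A_n(gz)A_n(z)^{-1}.
\end{equation}

\begin{lem}\label{lem:cont}
$X_Y$ is a free action of $G$, and it depends continuously on $Y\in\Act(H)$.
\end{lem}

\begin{proof}
For $g\in C_n$, the probability that $u_j(gz)\ne u_j(z)$ for some $j\ge1$ is at most $\delta_n+\sum_{j\le n}\mu_Z(u_j\circ g\ne u_j)$. As $n$ is arbitrary, this probability tends to $0$ as $g\to1$. Outside this event $g(z,\xi,y)=(gz,\xi,y)$. So the homomorphism $G\to\Aut(X_Y,\mu)$ is continuous. The action is free because it extends $Z$.

We regard $X_Y$ as an element of $\Act(G)$ through one fixed identification of $W\times[0,1]$ with $[0,1]$. For every $g\in C_n$, the value $c(g,z)$ lies in the finite set $\Lambda_n\Lambda_n^{-1}$ outside a set of measure $\delta_n$. Hence convergence in $\Act(H)$ implies convergence of the skew products, uniformly on compact subsets of $G$.
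\end{proof}

From now on we realize $Y$ as a continuous action on a compact metric space.

\subsection{Averaging along $\nu_n$}
For a finite-valued function $\zeta$ on $X_Y$, let $L_n\zeta(x)$ be the law of $\zeta(gx)$ for $g\sim\nu_n$. Since $\mu$ is invariant,
\begin{equation}\label{eq:L}
\int d(L_n\zeta,L_n\hat\zeta)\,d\mu\le\mu(\zeta\ne\hat\zeta).
\end{equation}

\begin{lem}\label{lem:sample}
Let $\zeta$ be a finite-valued function of $(\mathcal R_n(z),\xi_n,y_n)$, and let $p$ be its conditional law given $(\xi_n,y_n)$. Then $\int d(L_n\zeta,p)\,d\mu\le2\delta_n$. In particular,
\begin{equation}\label{eq:sample}
\int d(L_n\xi_{n-1},\mathsf m_{\xi_n})\,d\mu\le2\delta_n.
\end{equation}
\end{lem}

\begin{proof}
In $\zeta(gx)$, replace $(\xi_n,y_n)(gx)$ by $(\xi_n,y_n)(x)$. This costs at most $\delta_n$ by \eqref{eq:inv}. Then replace the law of $\mathcal R_n(gz)$ by the law of $\mathcal R_n$. This costs at most $\delta_n$ by \ref{S2}. The result is $p$, because $(\xi_n,y_n)$ is independent of $z$.
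\end{proof}

We can also bias a step so that the cocycle takes almost a prescribed value, while $w$ is still resampled.

\begin{prop}\label{prop:steer}
Let $h\in H$. Along a sequence of levels $n\to\infty$ there are finite measures $\lambda_n\ll\nu_n\times\mu$ on $G\times X_Y$ such that:
\begin{enumerate}
\item The images of $\lambda_n$ under $(g,x)\mapsto x$ and $(g,x)\mapsto gx$ tend to $\mu$ in total variation.
\item The set where \eqref{eq:inv} fails has $\lambda_n$-measure tending to $0$, and $c(g,z)\to h$ in $\lambda_n$-measure.
\item For all bounded measurable $F,F':X_Y\to\R$,
\[
\int|F(x)-F'(gx)|^2\,d\lambda_n\longrightarrow\iiint|F(w,y)-F'(\tilde w,hy)|^2\,d\mu_W(w)\,d\mu_W(\tilde w)\,d\mu_Y(y).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $i\to\infty$ along a sequence for which $O_i$ is eventually contained in any given neighborhood of $h$, and put $n=n_i$. Define
\[
\rho(z,\tilde z)=r_n^2\,\pi_{A_{n-1}(z),A_{n-1}(\tilde z)}\bigl(u_n(z),u_n(\tilde z)\bigr),\qquad
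d\lambda_n=\rho(z,gz)\,d\nu_n(g)\,d\mu(x).
\]
The function $\rho$ is $\mathcal R_n\times\mathcal R_n$-measurable, and $0\le\rho\le r_n$. Its integral over the single coordinate $z_n$ is $1$, and so is its integral over $\tilde z_n$.

The two images in (1) have densities $\int\rho(z,gz)\,d\nu_n(g)$ and $\int\rho(g^{-1}z,z)\,d\nu_n(g)$. By \ref{S2} and the symmetry of $\nu_n$, both are within $r_n\delta_n=1/r_n$ of $1$ in $L^1$. This proves (1).

The set where \eqref{eq:inv} fails has $\lambda_n$-measure at most $1/r_n$. Under $\nu_n\times\mu$, the law of $(\mathcal R_n(z),\mathcal R_n(gz))$ is within $\delta_n$ of the product law, and $(\xi_n,y)$ is independent of $(g,z)$. Therefore, in the $\lambda_n$-integral of a function of these four variables that is bounded by $1$, we may replace $gz$ by an independent point $\tilde z\sim\mu_Z$ and use the weight $\rho(z,\tilde z)$. The error is at most $2/r_n$. Together with \ref{A2} this proves (2).

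We next show that
\begin{equation}\label{eq:indep}
\int f(w)f'(gw)\,d\lambda_n\longrightarrow\int f\,d\mu_W\int f'\,d\mu_W
\end{equation}
whenever $f,f'$ are $\mathcal Q_m\vee\sigma(\xi_m)$-measurable and bounded by $1$. Let $n\ge m+2$. Then $f$ and $f'$ are functions of $(\mathcal R_n(z),\xi_n)$. By the previous paragraph, the left side of \eqref{eq:indep} is
\[
\E\bigl[\rho(z,\tilde z)f(z,e)f'(\tilde z,e)\bigr]+O(1/r_n),
\]
where $z,\tilde z\sim\mu_Z$ and a uniform $e\in E_n$ are independent, and $e$ stands for $\xi_n$.

Since $a_{n-1}\equiv1$, the weight $\rho$ does not depend on $z_{n-1}$ or $\tilde z_{n-1}$. We integrate these two coordinates first. Regard $f$ as a function of $(z_0,\dots,z_{n-2},\xi_{n-2})$, where $\xi_{n-2}=\xi_{n-1}(u_{n-1})$. By Lemma~\ref{lem:contract}, its integral over $z_{n-1}$ is within $(2/r_{n-1})^{1/2}$ in $L^2$ of $\bar f=\E[f\mid\mathcal Z_{n-2}]$. The same holds for $f'$. The weight $\rho$ changes neither the law of $(z,e)$ nor that of $(\tilde z,e)$. So the expectation equals $\E[\rho(z,\tilde z)\bar f(z)\bar f'(\tilde z)]+o(1)$. Integrating over $z_n$ removes $\rho$, and \eqref{eq:indep} follows.

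Now let $F=f\otimes\varphi$ and $F'=f'\otimes\varphi'$ with $\varphi,\varphi'\in C(Y)$. By (2), \eqref{eq:indep}, and the independence of $y$ from $(g,w)$,
\[
\int F(x)F'(gx)\,d\lambda_n\longrightarrow\iiint F(w,y)F'(\tilde w,hy)\,d\mu_W(w)\,d\mu_W(\tilde w)\,d\mu_Y(y).
\]
The algebras $\mathcal Q_m\vee\sigma(\xi_m)$ increase and generate, so such products span a dense subspace of $L^2(\mu)$. By (1) and the Cauchy--Schwarz inequality, the limit extends to all bounded $F,F'$. Expanding the square gives (3).
\end{proof}

\section{Proof of Theorem~\ref{thm:functor}}\label{sec:proof}

\subsection{Proof of the mixing properties}
Let $\mathcal T_n$ be the $\sigma$-algebra on $X_Y$ generated by $(z_j)_{j>n}$, $(\xi_j)_{j\ge n}$, and $y_n$. These $\sigma$-algebras decrease. They are $G$-invariant, because the listed variables at $gx$ are computed from the same variables at $x$. The conditional law of $((\xi_j)_{j\ge n},y_n)$ given $z$ depends only on $(z_j)_{j>n}$, so $\mathcal T_n$ is independent of $\mathcal Z_n$. Together $\mathcal Z_n$ and $\mathcal T_n$ generate. Hence, as representations of $G$,
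\[
L^2(X_Y)\ominus L^2(\mathcal T_n)\cong L^2_0(\mathcal Z_n)\otimes L^2(\mathcal T_n).
\]
This representation is weakly mixing, and it is mixing in the Haagerup case. So it suffices to show that $\bigcap_n\mathcal T_n$ is trivial.

If $F$ is measurable for $\mathcal Z_m\vee\sigma(\xi_m,y)$ and $n\ge m$, then $F$ is a function of $(z_0,\dots,z_n,\xi_n,y_n)$, and so $\E[F\mid\mathcal T_n]=\E[F\mid\xi_n,y_n]$. By density, the difference of these conditional expectations tends to $0$ in $L^2$ for every $F\in L^2(\mu)$.

Let $F$ be bounded and measurable for $\bigcap_n\mathcal T_n$. Then $\E[F\mid\xi_n,y_n]\to F$ in $L^2$. For any $h\in H$, parts (1) and (2) of Proposition~\ref{prop:steer} now give $\int|F(x)-F(gx)|^2\,d\lambda_n\to0$. By part (3), $F(w,y)=F(\tilde w,hy)$ almost everywhere. Thus $F$ is an $H$-invariant function of $y$, and it is constant because $Y$ is ergodic.

\subsection{Factor maps preserve the codewords}
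Let $\Phi:X_Y\to X_{Y'}$ be a factor map. We write $u_n',\xi_n',A_n',y',y_n'$ for the variables of $X_{Y'}$ composed with $\Phi$. All variables now live on $(X_Y,\mu)$. Since $\Phi$ is equivariant and measure-preserving, $\xi'_n$ is uniform, and \eqref{eq:sample} and the first two identities in \eqref{eq:inv} hold for the primed variables as well.

\begin{prop}\label{prop:recognize}
We have $\mu(\xi_n'\ne\xi_n)\to0$ as $n\to\infty$.
\end{prop}

\begin{proof}
Let $\varepsilon>0$, and choose $k\ge1$ with $12\sum_{n>k}r_n^{-1/2}<\varepsilon$. Choose $m>k$ and a finite partition $\mathcal P$ of $Y$ such that $\xi_k'$ agrees with a function of $(\mathcal Q_m(z),\xi_m,\mathcal P(y))$ outside a set of measure $\varepsilon$. Put
\[
\eta_n=\bigl(\mathcal P(Ay_n)\bigr)_{A\in\Lambda_n}.
\]
By \ref{A1}, $\eta_n$ takes at most $|\mathcal P|^n$ values. Moreover, $\eta_{n-1}$ is a function of $(u_n,\eta_n)$, and $\mathcal P(y)$ is a function of $(u_1,\dots,u_m,\eta_m)$. Define
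\[
\mathcal A_n=\begin{cases}\mathcal Q_m^{(n)}\vee\sigma(\xi_m,\eta_m),&k\le n\le m,\\ \sigma(\xi_n,\eta_n),&n>m,\end{cases}
\qquad\beta_n=\err(\xi_n'\mid\mathcal A_n).
\]
Then $\beta_k\le\varepsilon$.

\emph{Step 1: $\beta_n\le2\varepsilon$ for all $n\ge k$.}
Let $n>k$, and let $\hat\xi:X_Y\to E_{n-1}$ be $\mathcal A_{n-1}$-measurable with $\mu(\hat\xi\ne\xi_{n-1}')=\beta_{n-1}$. We claim that there is an $\mathcal A_n$-measurable random probability vector $p_n$ with
\begin{equation}\label{eq:pn}
\int d(L_n\hat\xi,p_n)\,d\mu\le2\delta_n.
\end{equation}

Suppose $n\le m$ and $g\in S_n\subset C_m$. Then $\mathcal Q_m^{(n)}(z)$ determines $\mathcal Q_m^{(n-1)}(gz)$. By \eqref{eq:inv}, $(\xi_m,\eta_m)(gx)=(\xi_m,\eta_m)(x)$ outside a set of measure $\delta_m\le\delta_n$. So $\hat\xi\circ g$ agrees with an $\mathcal A_n$-measurable function outside that set, and averaging over $g$ gives \eqref{eq:pn}.

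Suppose $n>m$. Then $\hat\xi$ is a function of $(\mathcal R_n(z),\xi_n,\eta_n)$; for $n=m+1$ we use here that $\mathcal R_{m+1}$ refines $\mathcal Q_m^{(m)}$. Its conditional law given $(\xi_n,y_n)$ depends only on $(\xi_n,\eta_n)$. We take this law as $p_n$, and Lemma~\ref{lem:sample} gives \eqref{eq:pn}.

Combining \eqref{eq:pn}, \eqref{eq:L}, and the primed version of \eqref{eq:sample}, we obtain
\begin{equation}\label{eq:close}
\int d(p_n,\mathsf m_{\xi_n'})\,d\mu\le\beta_{n-1}+4\delta_n.
\end{equation}
Lemma~\ref{lem:decode} yields $\beta_n\le\beta_{n-1}+12r_n^{-1/2}$. This proves Step 1.

\emph{Step 2: comparison with $\xi_n$.}
Let $n\ge m+2$. Now $\hat\xi$ is a function of $(\xi_{n-1},\eta_{n-1})$ alone. So each value $\eta$ of $\eta_n$ determines a map $\kappa_\eta:[r_n]\times E_{n-1}\to E_{n-1}$ such that
\[
\hat\xi=\kappa_{\eta_n}(u_n,\xi_n(u_n)).
\]
The vector $p_n$ is supported on $\{\kappa_{\eta_n}(u,\xi_n(u)):u\in[r_n]\}$. Let $B$ be the union of the sets $B_{\kappa_\eta}$ from \ref{C4}. Then $|B|/|E_n|\le2|\mathcal P|^nr_n^{-8}$.

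If $\xi_n$ and $\xi_n'$ are distinct and lie outside $B$, and if $\xi_n'\in\Gamma_n$, then \ref{C4} gives $d(p_n,\mathsf m_{\xi_n'})\ge1-18/r_n$. Both $\xi_n$ and $\xi_n'$ are uniform. Hence \eqref{eq:good}, \eqref{eq:close}, and Step 1 imply
\[
\mu(\xi_n\ne\xi_n')\le2\varepsilon+4\delta_n+\frac{20}{r_n}+\frac{4|\mathcal P|^n}{r_n^8}.
\]
The right side tends to $2\varepsilon$, because $r_n$ grows doubly exponentially.
\end{proof}

To compare the two cocycles we need eventual equality. It comes from the fact that different words rarely share a letter.

\begin{lem}\label{lem:eventually}
Almost surely, $u_n'=u_n$ for all sufficiently large $n$.
\end{lem}

\begin{proof}
Let $J_n=\{\xi_{n-1}=\xi_{n-1}',\ \xi_n\ne\xi_n'\}$. We compute $\mu(J_n)$ as the probability that $gx\in J_n$ under $\nu_n\times\mu$. For fixed $x$, the probability that $\xi_{n-1}(gx)=\xi'_{n-1}(gx)$ is at most $1-d(L_n\xi_{n-1}(x),L_n\xi'_{n-1}(x))$. Using \eqref{eq:inv}, then \eqref{eq:sample}, and then \eqref{eq:good}, we get
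\begin{align*}
\mu(J_n)&\le2\delta_n+\int_{\{\xi_n\ne\xi_n'\}}\bigl(1-d(L_n\xi_{n-1},L_n\xi_{n-1}')\bigr)\,d\mu\\
&\le6\delta_n+\int_{\{\xi_n\ne\xi_n'\}}\bigl(1-d(\mathsf m_{\xi_n},\mathsf m_{\xi_n'})\bigr)\,d\mu\ \le\ 6\delta_n+\frac{22}{r_n}.
\end{align*}
So almost surely only finitely many $J_n$ occur. By Proposition~\ref{prop:recognize}, almost surely $\xi_n=\xi_n'$ infinitely often. It follows that $\xi_n=\xi_n'$ for all large $n$. For such $n$,
\[
\xi_n(u_n)=\xi_{n-1}=\xi'_{n-1}=\xi_n(u_n').
\]
By \ref{C3} and the Borel--Cantelli lemma, $\xi_n$ has no repeated letter for large $n$. Hence $u_n=u_n'$.
\end{proof}

\subsection{Recovering the $H$-action}
If $\theta:Y\to Y'$ is a factor map or an isomorphism, then so is $\operatorname{id}_W\times\theta:X_Y\to X_{Y'}$. It remains to prove the converse statements. Let $\Phi$ be as above.

Since $y'_{n-1}=a_n(u_n')y_n'$, Lemma~\ref{lem:eventually} shows that the sequences in
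\[
\psi(x)=\lim_{n\to\infty}A_ny_n',\qquad b(x)=\lim_{n\to\infty}A_n'A_n^{-1}
\]
are almost surely eventually constant. The function $b$ takes countably many values, and $y'=b\psi$. By \eqref{eq:inv} and the Borel--Cantelli lemma, for each $g$ we have
\[
\psi(gx)=c(g,z)\psi(x)\quad\text{almost everywhere}.
\]

Let $h\in H$ and $\varphi\in C(Y')$. Apply Proposition~\ref{prop:steer} with $F(x)=\varphi(h\psi(x))$ and $F'=\varphi\circ\psi$. By part (2) and the last identity, $\int|F(x)-F'(gx)|^2\,d\lambda_n\to0$. Letting $\varphi$ run through a countable dense set, we deduce from part (3) that
\[
\psi(\tilde w,hy)=h\psi(w,y)\quad\text{for almost all }(w,\tilde w,y).
\]
For $h=1$ this says that $\psi(w,y)=\theta(y)$ for some measurable $\theta:Y\to Y'$. For general $h$ it says that $\theta$ is equivariant.

We have $\theta(y)=b^{-1}y'$, where $y'$ has law $\mu_{Y'}$ and $b$ takes countably many values. Hence $\theta_*\mu_Y\ll\mu_{Y'}$. Both measures are invariant and $\mu_{Y'}$ is ergodic, so they are equal. Thus $\theta$ is a factor map, which proves part (1) of Theorem~\ref{thm:functor}.

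If $\Phi$ is an isomorphism, the same argument for $\Phi^{-1}$ gives a factor map $\theta':Y'\to Y$ with $\theta'(y')=\lim_nA_n'y_n=by$. Then, almost surely,
\[
\theta'(\theta(y))=\theta'(b^{-1}y')=b^{-1}\theta'(y')=y.
\]
So $\theta$ is an isomorphism. This proves part (2) and completes the proof of Theorem~\ref{thm:functor}.\qed

\section{Groups with property (T)}\label{sec:T}

Let $G$ be non-compact with property (T). A \emph{cocycle} of an action $X$ is now a continuous map $g\mapsto b_g\in L^0(X,\T)$ with $b_{gg'}=(b_g\circ g')\,b_{g'}$. Call it \emph{elementary} if $b_g=\chi(g)\,(f\circ g)/f$ for a character $\chi$ of $G$ and some $f\in L^0(X,\T)$. The group $\mathcal H(X)$ of cocycles modulo elementary ones is an isomorphism invariant of $X$.

The next lemma is a case of Popa's cocycle superrigidity theorem \cite{Po07}; see \cite{Fu} for lcsc groups.

\begin{lem}\label{lem:popa}
Every cocycle of $\Pi=\Pi(M)$ is elementary.
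\end{lem}

\begin{proof}
Identify $M$ with $[0,1)$. Then $\Pi\times\Pi$ is the Poisson process with marks in $[0,1)\sqcup[1,2)=\R/2\Z$. Rotating the marks gives a continuous flow $(\tau_t)$ on $\Pi\times\Pi$. It commutes with $G$, and $\tau_1$ exchanges the two coordinates.

Given a cocycle $b$, put $b^t_g=b_g\circ\operatorname{pr}_1\circ\tau_t$. As $s\to t$, the cocycles $v=b^s/b^t$ tend to $1$ in $L^2$, uniformly on compact subsets of $G$. Consider the unitary representation $(\pi_gF)(gx)=v_g(x)F(x)$. For $s$ close to $t$, the constant function $1$ is almost invariant on a Kazhdan set, so there is a non-zero invariant vector $F$. Its modulus is constant by ergodicity, so $v$ is a coboundary. Thus the cohomology class of $b^t$ is locally constant in $t$, hence constant. Comparing $t=0$ with $t=1$, we obtain $F\in L^0(\Pi^2,\T)$ with
\[
F(g\omega,g\omega')=b_g(\omega)\overline{b_g(\omega')}F(\omega,\omega').
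\]

The function $F(\omega_1,\omega_2)\overline{F(\omega_3,\omega_2)}F(\omega_3,\omega_4)\overline{F(\omega_1,\omega_4)}$ on $\Pi^4$ is invariant, hence constant. Fixing typical $\omega_3,\omega_4$, we find that $F(\omega,\omega')=f(\omega)f'(\omega')$. Separating the variables in the displayed identity shows that $b_gf/(f\circ g)$ is a constant $\chi(g)$. By the cocycle identity, $\chi$ is a character.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:T}]
We present countable abelian groups as quotients $\Z^{(\N)}/N$ of the free abelian group of countable rank. The dual of such a quotient is the compact group $K=N^\perp\le\T^\N$. Take $M=[0,1]\times\T^\N$, and let $\T^\N$ act on $\Pi=\Pi(M)$ by translating all marks simultaneously. This action commutes with $G$. It is free, because the $[0,1]$-marks are distinct. Put
\[
X_N=\Pi/K.
\]
This $G$-action is mixing as a factor of $\Pi$, and free as an extension of $\Pi([0,1])$.

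A Borel section for $\T^\N\to\T^\N/K$ identifies the $K$-space $M$ with $[0,1]\times K$. So isomorphic quotients $\Z^{(\N)}/N$ give isomorphic actions.

For the converse we compute $\mathcal H(X_N)$, following \cite{Po06}. Let $\mathcal E$ be the group of $f\in L^0(\Pi,\T)$ that are eigenfunctions of $K$. Since $K$ acts freely, $\Pi\cong X_N\times K$ as a $K$-space. So passing to eigenvalues gives
\[
\mathcal E/L^0(X_N,\T)\cong\widehat K\cong\Z^{(\N)}/N.
\]
For $f\in\mathcal E$ the cocycle $(f\circ g)/f$ is $K$-invariant, which defines a homomorphism $\mathcal E\to\mathcal H(X_N)$.

This homomorphism is onto. By Lemma~\ref{lem:popa}, any cocycle of $X_N$ has the form $\chi(g)(f\circ g)/f$ with $f\in L^0(\Pi,\T)$. For $k\in K$ the function $(f\circ k)/f$ is then $G$-invariant, hence constant, so $f\in\mathcal E$.

If $f$ is in the kernel, then $f/f_0$ is an eigenfunction of $G$ for some $f_0\in L^0(X_N,\T)$. It is constant by mixing. So the kernel is $L^0(X_N,\T)$, and $\mathcal H(X_N)\cong\Z^{(\N)}/N$.

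Finally, we check that the assignment is Borel. Write $\Pi=\Pi_0\times\T^\N$ using a Borel section. The $K$-orbits are the fibers of the map
\[
(\omega_0,t)\mapsto\bigl(\omega_0,(\gamma(t)^{1_N(\gamma)})_{\gamma\in\Z^{(\N)}}\bigr),
\]
which is jointly Borel in $(N,\omega_0,t)$. Compose it with a fixed Borel isomorphism onto $[0,1]$, and then with the distribution function of the atomless image measure. This gives jointly Borel identifications of the spaces $X_N$ with $[0,1]$. The matrix coefficients of the resulting elements of $\Act(G)$ are Borel functions of $N$, as required.
\end{proof}

\end{document}
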